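# Periodic orbits of low energy near a Morse–Bott minimum and Arnold's problem for magnetic fields

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Let $(P,\omega)$ be a symplectic manifold, and let $H$ be a smooth function with a nondegenerate minimum, equal to zero, along a closed connected submanifold $M$. Thus the Hessian of $H$ at each $x\in M$ is nonnegative and has kernel $T_xM$. We work in a small neighborhood of $M$.

Our subject is the existence and the number of closed orbits of the Hamiltonian field $X_H$ on the level $\{H=\varepsilon^2/2\}$, for **every** sufficiently small $\varepsilon>0$.

The basic example is a charge on a closed Riemannian manifold $(M,g)$ in a magnetic field, that is, a closed 2-form $F$. Here $P=T^*M$, the canonical form is twisted by $F$, and $H=|p|^2/2$. Arnold's problem [A] asks for lower bounds, in terms of the topology of $M$, on the number of closed trajectories.

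When $M$ is a point and $\dim P=2n$, Weinstein [W] found $n$ closed orbits on each low level (see also Moser [M]). For a nowhere vanishing field on an oriented surface, Ginzburg [G] obtained the bounds of Morse and of Lusternik–Schnirelmann type.

Ginzburg and Kerman [GK] and Kerman [K] extended such bounds to higher dimensions and to symplectic submanifolds $M$. They needed restrictive hypotheses, notably on the frequencies of the linearized flow. The difficulty is that these frequencies vary along $M$, cross, and pass through resonances.

Without such hypotheses, the results known to us give one orbit. For almost all low levels it was found by Schlenk [S] for magnetic fields and by Gürel [Gu] for nowhere coisotropic $M$. For all low levels it was found by Ginzburg and Gürel [GG] and Usher [U] when $M$ is symplectic, and by Assenza [As] for nowhere vanishing magnetic fields. The most recent work, by Assenza, Benedetti and Macarini [ABM], establishes the existence and localization of periodic magnetic geodesics with every low energy.

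Here we prove the sharp bound of Morse type with no hypothesis on crossings or resonances. We also prove existence whenever $M$ is not coisotropic.

The action is replaced by auxiliary functionals satisfying the Palais–Smale condition. Minimax gives extremals of known Morse index. For parts 1)–3) of the Main Theorem we adapt an estimate of Bahri and Taimanov [BT], in which a trace of the second variation converts the index into a bound on the length. In [BT] this trace is the Ricci curvature of the Lagrangian system. For us it is the sum of the frequencies, and the estimate is two-sided, so it also locates the orbit. A comparison of index and period was used in the present problem, within Floer theory, in [GG].

We need some definitions. The nonzero eigenvalues of the linearization of $X_H$ at $x\in M$ are
$$\pm ia_1(x),\dots,\pm ia_{n(x)}(x),\qquad a_j(x)>0 .$$
We call the $a_j(x)$ the *frequencies* and put
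$$f(x)=a_1(x)+\dots+a_{n(x)}(x).$$
The function $f$ vanishes exactly where $T_xM$ is coisotropic. If $M$ is symplectic, then $2n(x)$ is its codimension. In the magnetic case $2n(x)$ is the rank of $F_x$.

A closed orbit, possibly multiply covered, is *nondegenerate* if its linearized Poincaré map on the energy level has no eigenvalue $1$. We write $\mathrm{SB}(M)$ for the sum of the rational Betti numbers of $M$, and $\mathrm{CL}(M)$ for its rational cup-length.

**Main Theorem.** *There are $\varepsilon_0,T_0>0$ such that for every $\varepsilon\in(0,\varepsilon_0)$ the number $\mathcal N$ of geometrically distinct closed orbits of period at most $T_0$ on $\{H=\varepsilon^2/2\}$ has the following properties.*

*1) If $M$ is not a coisotropic submanifold, then $\mathcal N\ge1$.*

*2) If $n(x)$ is a positive constant and $f$ has finitely many critical points, then $\mathcal N\ge \mathrm{CL}(M)+1$.*

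*Suppose in addition that the closed orbits of period at most $T_0$ on this level are nondegenerate.*

*3) If $M$ is nowhere coisotropic, then $\mathcal N\ge\mathrm{SB}(M)$.*

*4) If $n(x)\equiv n$, then $\mathcal N\ge n\,\mathrm{SB}(M)$.*

The proof is given in §3.

In particular, for any metric and any symplectic magnetic field on $M^{2n}$, each nondegenerate low level carries at least $n\,\mathrm{SB}(M)$ closed trajectories. This settles the nondegenerate form of Arnold's problem at low energy in all dimensions. The bound in 4) is attained, and the hypothesis of 1) cannot be omitted.

For degenerate levels our results are partial. The bound suggested by [GK, K] is $\mathrm{CL}(M)+n$. We prove it under a nonresonance condition which allows crossings (Theorem 4), but not in general.

## §2. Small loops, auxiliary functionals, and their properties

The plan is as follows. Having fixed a bound for the periods, we replace the action by a circle-invariant function $S_\varepsilon$ on a compact part of a finite-dimensional manifold. We show that a critical point of period $2\pi\tau$ over $x\in M$ has index $2\tau f(x)$, up to an error independent of $\tau$. We then compute the cohomology of the sublevel sets in a range of degrees. In §3 the orbits are counted by means of their high iterates.

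Choose a complement $N$ of $TM$ in $TP|_M$. Let $d$ be its rank and $\pi:T_xP\to N_x$ the projection along $T_xM$. The Hessian of $H$ is a scalar product $(\cdot,\cdot)$ on $N$. Define $X_H$ and $J:N_x\to T_xP$ by
$$\omega(\eta,X_H)=dH(\eta),\qquad \omega(\eta,Jw)=(w,\pi\eta).$$
The linearization of $X_H$ at $x$ is $J\pi$. It has the same nonzero eigenvalues as $B=\pi J$, which is skew because $(w,Bw')=\omega(Jw',Jw)$. The image of $J$ is the symplectic orthogonal of $T_xM$, so $B_x=0$ exactly when $T_xM$ is coisotropic.

The frequencies are the positive eigenvalues of the Hermitian operator $A=-iB$ on $N\otimes\mathbb C$. Hence $f=\frac12\operatorname{tr}|A|$ is continuous, and it is smooth if $n(x)$ is constant.

Loops are parametrized by $t\in S^1=\mathbb R/2\pi\mathbb Z$. We denote the mean over $S^1$ by $\langle\cdot\rangle$ and the corresponding $L^2$-norm by $\|\cdot\|$. Let $\mathcal E_K\to M$ be the bundle of $N$-valued polynomials
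$$z(t)=\frac1{\sqrt2}\sum_{k=1}^K\big(z_ke^{ikt}+\bar z_ke^{-ikt}\big),\qquad z_k\in N_x\otimes\mathbb C ,$$
and let $\Sigma_K$ be its unit sphere bundle. Time shifts act on $\Sigma_K$ with finite stabilizers. The word "invariant" refers to this action. With $\partial^{-1}$ denoting the primitive of mean zero, put
$$q(x,z)=\big\langle(z,B_x\partial^{-1}z)\big\rangle=\sum_{k=1}^K\frac1k\,(A_xz_k,z_k), \tag{2.1}$$
where the last product is Hermitian. The positive eigenvalues of this form are the numbers $a_j(x)/k$.

The next lemma is a finite-dimensional reduction in the manner of [M, FR], applied after a rescaling as in [GK]. The auxiliary variable in its proof comes from Clarke's duality [C].

**Lemma 1.** *Let $D\subset\Sigma_K$ be a compact invariant set on which $q>0$ and*
$$a_j(x)/q(x,z)\notin\{K+1,K+2,\dots\}\quad\text{for all } j. \tag{2.2}$$
*Near $D$ there are invariant functions $S_\varepsilon$, smooth in $(\varepsilon,x,z)$ for small $\varepsilon\ge0$, with $S_0=1/q$ and with the following properties for small $\varepsilon>0$.*

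*1) Each critical point $(x,z)$ of $S_\varepsilon$ determines a loop $\gamma$ and a number $\tau=S_0(x,z)+O(\varepsilon)$ such that*
$$\dot\gamma=\tau X_H(\gamma),\qquad H(\gamma)=\varepsilon^2/2,\qquad \operatorname{dist}(\gamma(t),x)=O(\varepsilon).$$

*2) The map $(x,z)\mapsto(\gamma,\tau)$ is injective and commutes with time shifts. In particular, if $\gamma$ is a $k$-fold cover, then $z_l=0$ for $l<k$.*

*3) If this orbit, of period $2\pi\tau$, is nondegenerate, then the critical circle through $(x,z)$ is nondegenerate.*

**Proof of Lemma 1.** Choose symplectic charts $\phi_x:(T_xP,0)\to(P,x)$, smooth in $x\in M$, with $d\phi_x(0)=\mathrm{id}$. They are given by Moser's proof of the Darboux theorem, applied to an exponential map. The function
$$h_\varepsilon(x,\xi)=\varepsilon^{-2}H(\phi_x(\varepsilon\xi))$$
extends smoothly to $\varepsilon=0$, and $h_0=|\pi\xi|^2/2$.

Let $\mathcal H_x$ be the space of $H^1$-loops in $T_xP$ with mean in $N_x$. For $\xi\in\mathcal H_x$ and $\tau>0$ put
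$$\mathcal F_\varepsilon(x,\xi,\tau)=\tfrac12\langle\omega(\xi,\dot\xi)\rangle-\tau\big(\langle h_\varepsilon(x,\xi)\rangle-\tfrac12\big).$$

For bounded $\xi$ and small $\varepsilon>0$, the map $(x,\xi)\mapsto\gamma=\phi_x(\varepsilon\xi)$ is a local diffeomorphism into the $H^1$-loop space of $P$. Indeed, in local trivializations its differential is
$$(\delta x,\eta)\mapsto\delta x+O(\varepsilon)\delta x+\varepsilon\eta ,$$
and $H^1(S^1,T_xP)=T_xM\oplus\mathcal H_x$.

This map is also injective. The point $x$ is $O(\varepsilon)$-close to $\gamma$ and is a zero of the tangential part of $\langle\phi_x^{-1}\gamma\rangle$. On a ball of radius $O(\varepsilon)$ the $x$-derivative of this expression is $-\mathrm{id}+O(\varepsilon)$, so the zero is unique.

In terms of $\gamma$ and a small disc $\Delta$ bounded by it,
$$\varepsilon^2\mathcal F_\varepsilon=\frac1{2\pi}\int_\Delta\omega-\tau\big(\langle H(\gamma)\rangle-\varepsilon^2/2\big).$$
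Hence the critical points of $\mathcal F_\varepsilon$ solve $\dot\gamma=\tau X_H(\gamma)$, $H(\gamma)=\varepsilon^2/2$. The kernel of the Hessian consists of the periodic solutions $(\delta\gamma,\delta\tau)$ of the linearized equation which are tangent to the level. For a nondegenerate orbit $\delta\gamma(0)$ must be parallel to $X_H$. Then $\delta\gamma=(\mathrm{const}+t\,\delta\tau)X_H$, and periodicity gives $\delta\tau=0$. So the kernel is one-dimensional.

Let $\Pi$ be the Fourier projection onto $\mathcal E_K$. For $w\in\mathcal E_K$ put
$$G_\varepsilon(x,\xi,w,\tau)=\mathcal F_\varepsilon(x,\xi,\tau)+\frac1{2\tau}\|w-\tau\Pi\pi\xi\|^2 .$$
Taking $w-\tau\Pi\pi\xi$ as a new variable, we see that $G_\varepsilon$ and $\mathcal F_\varepsilon$ have the same critical points and the same nullities. Write $w=rz$ with $r>0$ and $z\in\Sigma_K$. Then
$$G_0=\tfrac12\langle\omega(\xi,\dot\xi)\rangle-\frac\tau2\|(1-\Pi)\pi\xi\|^2-r\langle(z,\pi\xi)\rangle+\frac{r^2}{2\tau}+\frac\tau2 .$$

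We solve for $(\xi,r,\tau)$ with $(x,z)$ fixed. The derivative $\partial_\xi G_\varepsilon$ is a smooth map into the dual of the $L^2$-completion of $\mathcal H_x$. For $\varepsilon=0$ it is affine in $\xi$, and its linear part splits into Fourier blocks:

- $-\tau\,\mathrm{id}$ on $N_x$ for $k=0$;
- $ik$ for $1\le|k|\le K$;
- $ik-\tau J\pi$ for $|k|>K$.

In the last two cases we identify $T_xP$ with its dual by $\omega$. For $\tau$ near $1/q(x,z)$ all blocks are invertible by (2.2), and their inverses are $O(1/|k|)$. So the linear part is an isomorphism.

The critical point in $\xi$ is $\xi=rJ\partial^{-1}z$. The value of $G_0$ there is
$$\frac{r^2}2\Big(\frac1\tau-q(x,z)\Big)+\frac\tau2 .$$
This function of $(r,\tau)$ has the critical point $r=\tau=1/q$, with value $1/(2q)$. The point is nondegenerate, since the second derivative in $r$ vanishes there and the mixed derivative equals $-q$.

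The implicit function theorem continues this solution uniquely and smoothly to small $\varepsilon$, for $(x,z)$ near $D$. By uniqueness the continuation commutes with time shifts. Let $S_\varepsilon(x,z)$ be the value of $2G_\varepsilon$ at it. A critical point of $S_\varepsilon$ is then a critical point of $G_\varepsilon$ with the same nullity. This gives 1) and 3). Finally, $(\gamma,\tau)$ determines $x$, $\xi$ and $w=\tau\Pi\pi\xi$, which gives 2).

This proves Lemma 1.

From now on, except in Theorem 4, we choose a number $\tau_*$ and take
$$K>\tau_*\max f,\qquad D=\{q\ge1/\tau_*\}.$$
Then (2.2) holds. Sublevel sets are always taken in $D$, and $\varepsilon$ is chosen small after $\tau_*$ and $K$ have been fixed.

The following lemma is our counterpart of the estimate of length by index in [BT]. Its constant does not depend on $\tau_*$ or $K$.

**Lemma 2.** *Let $C=\dim P+1$. If $S$ is sufficiently $C^2$-close to $S_0$, then every critical point $(x,z)\in D$ of $S$ satisfies*
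$$\big|\operatorname{ind}(x,z)-2S_0(x,z)f(x)\big|\le C. \tag{2.3}$$

**Proof of Lemma 2.** First let $(x,z)$ be a critical point of $S_0$ with value $\tau$. Then $z$ is an eigenvector of the form (2.1) with eigenvalue $1/\tau$. On the tangent space to the fiber, the Hessian of $S_0$ is
$$\zeta\mapsto2\tau^2\big(\|\zeta\|^2/\tau-q(x,\zeta)\big).$$
Each pair $(j,k)$ with $k<\tau a_j(x)$ gives two negative directions, and there are at least $\tau f(x)-n(x)$ such pairs. The form is positive on the complement of the eigenspaces with $k\le\tau a_j(x)$, and there are at most $\tau f(x)$ such pairs. Allowing for the directions along $M$, we get
$$2\tau f(x)-d\le\operatorname{ind}\le\operatorname{ind}+\operatorname{nullity}\le2\tau f(x)+\dim M .$$

If $S\to S_0$ in $C^2$, then critical points of $S$ in $D$ subconverge to a critical point of $S_0$. Their indices eventually lie between its index and its index plus nullity. This proves Lemma 2.

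We use Čech cohomology with rational coefficients. Put
$$X=\Sigma_K/S^1,\qquad X_\tau=\{q\ge1/\tau\}/S^1\quad(0<\tau\le\tau_*).$$
Since the stabilizers are finite, the cohomology of these quotients is the equivariant cohomology. It therefore receives a homomorphism from $H^*(M)[u]$, where $\deg u=2$.

**Lemma 3.** *Let $V\subset M$ be closed and nonempty.*

*1) If $p<2\tau\min_Vf-\dim P$, then $H^*(V)[u]\to H^*(X_\tau|_V)$ is injective in degree $p$.*

*2) If $p>2\tau\max_Vf+\dim P$, then $H^p(X_\tau|_V)=0$.*

**Proof of Lemma 3.** Over a point $x$ write $z=z_++z_-$, where $z_+$ is the component in the eigenspaces of (2.1) with eigenvalues at least $1/\tau$. Their total complex dimension is
$$m(x)=\sum_j\lfloor\tau a_j(x)\rfloor,\qquad 2\tau f(x)-d\le2m(x)\le2\tau f(x).$$
Shrinking $z_-$ and normalizing retracts the fiber of $\{q\ge1/\tau\}$ equivariantly onto the unit sphere of these eigenspaces. So the fiber of $X_\tau$ has cohomology $\mathbb Q[u]/(u^{m(x)})$. The Leray spectral sequence of the proper map $X_\tau|_V\to V$ now gives 2).

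The fiber of the pair $(X,X_\tau)$ has no cohomology in degrees below $2m(x)$. Under the hypothesis of 1), the spectral sequence of the pair gives $H^p(X|_V,X_\tau|_V)=0$. Hence $H^p(X|_V)\to H^p(X_\tau|_V)$ is injective. By the Gysin sequence, $H^*(V)[u]\to H^*(X|_V)$ is injective in degrees below $2dK$, and $p<2m(x)\le2dK$. This proves Lemma 3.

We also use two standard facts of equivariant Morse theory [Wa].

(M1) Invariant functions with only nondegenerate critical circles are $C^2$-dense among invariant functions.

(M2) Let $a<b$ be regular values of an invariant function $S$, with $\{S\le b\}$ in the interior of $D$. If the critical circles with values in $(a,b)$ are nondegenerate, then the number of those of index $p$ is at least
$$\dim H^p\big(\{S\le b\}/S^1,\{S\le a\}/S^1\big).$$
Indeed, each such circle attaches to the quotient a $p$-disc divided by a finite group.

## §3. Proofs of the theorems

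**A) Existence and location of closed orbits.**

For a nonzero homogeneous class $\alpha\in H^*(M)$ put
$$c(\alpha)=\sup\{c:\ \alpha|_{\{f\ge c\}}\ne0\}.$$

**Theorem 1.** *Let $c=c(\alpha)>0$ and $0<\eta<c$. For every sufficiently small $\varepsilon$ the level $\{H=\varepsilon^2/2\}$ carries a closed orbit within distance $O(\varepsilon)$ of a point $x\in M$ with $|f(x)-c|<2\eta$. Its period is bounded independently of $\varepsilon$.*

**Proof of Theorem 1.** For a large integer $i$ put
$$p=2i+\deg\alpha,\qquad\tau_-=\frac i{c+\eta},\qquad\tau_+=\frac i{c-\eta},\qquad\tau_*=\tau_++4 .$$

The class $\alpha$ is nonzero on $\{f\ge c-\eta/2\}$. For large $i$, part 1) of Lemma 3 applies to this set with $\tau=\tau_+$. Hence $u^i\alpha\ne0$ on $X_{\tau_+}$.

The class $\alpha$ vanishes over $\{f\ge c+\eta/2\}$. For large $i$, part 2) of Lemma 3 shows that $u^i$ vanishes on the part of $X_{\tau_-}$ over $\{f\le c+\eta/2\}$. These two closed sets cover $M$, so $u^i\alpha=0$ on $X_{\tau_-}$.

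Fix a small $\varepsilon$. By (M1), approximate $S_\varepsilon$ by an invariant function $S$ with nondegenerate critical circles. We may assume that $|S-S_0|<1$ and that Lemma 2 applies to $S$. Choose regular values
$$a\in(\tau_--2,\tau_--1),\qquad b\in(\tau_++1,\tau_++2).$$
Then $u^i\alpha$ vanishes on $\{S\le a\}/S^1$ and does not vanish on $\{S\le b\}/S^1$. By (M2), $S$ has a critical point $(x,z)$ of index $p$ with $\tau_--3\le S_0(x,z)\le\tau_++3$. By (2.3),
$$\frac{p-C}{2(\tau_++3)}\le f(x)\le\frac{p+C}{2(\tau_--3)}. \tag{3.1}$$

Letting $S\to S_\varepsilon$, we obtain a critical point of $S_\varepsilon$ satisfying (3.1). The two sides of (3.1) tend to $c-\eta$ and $c+\eta$ as $i\to\infty$. So $|f(x)-c|<2\eta$ if $i$ was chosen large enough. Lemma 1 supplies the orbit. This proves Theorem 1.

If $M$ is not coisotropic, then $c(1)=\max f>0$. This gives part 1) of the Main Theorem.

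Under the hypotheses of part 2), $f$ is smooth and positive. Take classes $\beta_1,\dots,\beta_{\mathrm{CL}(M)}$ of positive degree with nonzero product. Since $f$ has finitely many critical points, the Lusternik–Schnirelmann theorem gives
$$c(1)>c(\beta_1)>c(\beta_1\beta_2)>\dots>c(\beta_1\cdots\beta_{\mathrm{CL}(M)})>0 .$$
For small $\eta$ and $\varepsilon$ the corresponding orbits lie near disjoint compact subsets of $M$, so they are distinct. This gives part 2).

In the magnetic case, replacing $g$ by $e^\varphi g$ multiplies $f$ by $e^{-\varphi}$. For a nonzero field of constant rank, part 2) therefore covers an open dense set of metrics in each conformal class.

**B) Counting by the growth of the index.**

**Theorem 2.** *Let $f>0$ everywhere. There is $T_0$ such that, for small $\varepsilon$, if the closed orbits of period at most $T_0$ on $\{H=\varepsilon^2/2\}$ are nondegenerate, then $\mathcal N\ge\mathrm{SB}(M)$.*

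**Proof of Theorem 2.** Choose an integer $p$ so large that
$$\mathrm{SB}(M)\,\frac{p-\dim M}{p+C}>\mathrm{SB}(M)-1 .$$
Choose $\tau$ with $p<2\tau\min f-\dim P$, and put $\tau_*=\tau+4$ and $T_0=2\pi\tau_*$. Let $b\in(\tau+1,\tau+2)$ be a regular value of $S_\varepsilon$.

The set $\{S_\varepsilon\le b\}/S^1$ contains $X_\tau$. By Lemma 3, $H^*(M)[u]$ injects into its cohomology in degrees at most $p$. By Lemma 1 and (M2), there are at least $\mathrm{SB}(M)(p-\dim M)/2$ critical circles of index at most $p$.

Suppose that one of them, passing through $(x,z)$, gives a $k$-fold cover of a simple orbit. Then $z_l=0$ for $l<k$, so $q(x,z)\le f(x)/k$ by (2.1). By (2.3),
$$2k\le2S_0(x,z)f(x)\le p+C .$$
Thus each simple orbit accounts for at most $(p+C)/2$ of these circles. The choice of $p$ gives $\mathcal N>\mathrm{SB}(M)-1$. This proves Theorem 2, and with it part 3) of the Main Theorem.

**C) The sharp bound.**

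Suppose that $n(x)\equiv n>0$. The positive eigenspaces of $A$ then form a complex bundle $E$ of rank $n$. Consider the function $q_1(x,[v])=(A_xv,v)/|v|^2$ on the projective bundle $\mathbb P(N\otimes\mathbb C)$, and put
$$Y_t=\{q_1\ge1/t\},\qquad Y=\{q_1>0\}.$$
As in Lemma 3, $Y$ deformation retracts onto $\mathbb P(E)$. By the Leray–Hirsch theorem, $\dim H^*(Y)=n\,\mathrm{SB}(M)$.

We shall find this much cohomology in one short interval of large periods. The use of a common near-multiple of several periods is borrowed from the common index jump of Long and Zhu [LZ].

We need Borel's inequality [Br, Ch. III, §10]. If a circle acts with finitely many orbit types on a compact finite-dimensional pair $(Z,Z')$, then
$$\dim H^*(\operatorname{Fix}Z,\operatorname{Fix}Z')\le\dim H^*(Z,Z'). \tag{3.2}$$

**Lemma 4.** *For every $\delta>0$ there are $\tau_*$ and regular values $a<b<\tau_*-1$ of $S_0$ such that $b-a<2\delta$ and*
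$$\dim H^*(X_b,X_a)\ge n\,\mathrm{SB}(M).$$

**Proof of Lemma 4.** Let $\rho(t)$ be the rank of the restriction $H^*(Y)\to H^*(Y_t)$. It is a nondecreasing integer-valued function. It vanishes for small $t$, and it equals $n\,\mathrm{SB}(M)$ once $Y_t\supset\mathbb P(E)$. Let $t_1,\dots,t_s$ be its points of discontinuity. The exact sequence of a pair gives
$$\dim H^*(Y_{t'},Y_t)\ge\rho(t')-\rho(t)\qquad(t<t'). \tag{3.3}$$

By Dirichlet's theorem on simultaneous approximation, there are a number $T>\delta$ and positive integers $k_1,\dots,k_s$ with
$$|T-k_lt_l|<\delta/2\qquad(l=1,\dots,s).$$
Put $\tau_*=T+\delta+2$, and take $K$ also larger than all the $k_l$. By Sard's theorem, choose regular values $a\in(T-\delta,T-\delta/2)$ and $b\in(T+\delta/2,T+\delta)$ of $S_0$. Then
$$a/k_l<t_l<b/k_l\qquad(l=1,\dots,s). \tag{3.4}$$

The function $S_0$ has a second circle of symmetries,
$$(z_1,\dots,z_K)\mapsto(e^{i\theta}z_1,\dots,e^{i\theta}z_K).$$
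It commutes with time shifts, so it acts on $(X_b,X_a)$. A point of $X$ is fixed exactly when the vector $(iz_k)$ is a real multiple of the vector $(ikz_k)$. This means that only one $z_k$ is nonzero. On the $k$-th fixed component we have $q=q_1/k$. Hence the fixed pair is the disjoint union of the pairs $(Y_{b/k},Y_{a/k})$, $1\le k\le K$.

By (3.2) and (3.3),
$$\dim H^*(X_b,X_a)\ge\sum_{k=1}^K\big(\rho(b/k)-\rho(a/k)\big).$$
By (3.4), every jump of $\rho$ is counted on the right at least once. This proves Lemma 4.

**Theorem 3.** *Let $n(x)\equiv n>0$. There is $T_0$ such that, for small $\varepsilon$, if the closed orbits of period at most $T_0$ on $\{H=\varepsilon^2/2\}$ are nondegenerate, then $\mathcal N\ge n\,\mathrm{SB}(M)$.*

**Proof of Theorem 3.** The field $X_H$ is Lipschitz near $M$. Hence the periods of its nonconstant closed orbits near $M$ are bounded below by a positive number [Y], which we write as $2\pi\sigma$. Apply Lemma 4 with $\delta=\sigma/4$, and put $T_0=2\pi\tau_*$.

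For small $\varepsilon$ the numbers $a$ and $b$ are regular values of all the functions $S_{\varepsilon'}$, $0\le\varepsilon'\le\varepsilon$. So the pair $(\{S_\varepsilon\le b\},\{S_\varepsilon\le a\})$ is equivariantly diffeomorphic to the corresponding pair for $S_0$. By Lemma 1, Lemma 4 and (M2), $S_\varepsilon$ has at least $n\,\mathrm{SB}(M)$ critical circles with values in $(a,b)$.

The periods of the resulting orbits differ by at most $2\pi(2\delta+O(\varepsilon))<2\pi\sigma$. Two different iterates of one simple orbit have periods differing by at least $2\pi\sigma$. So two of our circles which give the same geometric orbit give the same iterate of it, and they coincide by part 2) of Lemma 1.

This proves Theorem 3. Taking the largest of the constants $T_0$ and the smallest of the bounds on $\varepsilon$ completes the proof of the Main Theorem.

**D) Further bounds on degenerate levels.**

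The next two results need no nondegeneracy.

**Theorem 4.** *Let $n(x)\equiv n>0$. Suppose that at each critical point $(x,[v])\in Y$ of $q_1$, no frequency $a_j(x)$ equals $k\,q_1(x,[v])$ with an integer $k\ge2$. Then every sufficiently low level carries at least $\mathrm{CL}(M)+n$ geometrically distinct closed orbits.*

The hypothesis holds, for example, if at each point the largest frequency is less than twice the smallest.

**Proof of Theorem 4.** Take $K=1$, so that $X=\mathbb P(N\otimes\mathbb C)$. The critical set of $q_1$ in $Y$ is a compact subset of $\mathbb P(E)$, and its preimage $D\subset\Sigma_1$ satisfies (2.2). Let $\chi$ be an invariant cutoff function, equal to $1$ near $D$ and compactly supported where Lemma 1 defines $S_\varepsilon$.

The function $S_0+\chi(S_\varepsilon-S_0)$ is proper and bounded below on $Y$. For small $\varepsilon$ all its critical points lie in the interior of $\{\chi=1\}$. By the Leray–Hirsch theorem, the cup-length of $Y$ is at least $\mathrm{CL}(M)+n-1$. Hence there are at least $\mathrm{CL}(M)+n$ critical points. Since $z_1\ne0$, part 2) of Lemma 1 shows that the corresponding orbits are simple and distinct. This proves Theorem 4.

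**Theorem 5.** *Let $f\not\equiv0$. Suppose that at each point where $f$ attains its maximum, the frequencies are linearly independent over $\mathbb Q$ and all have nonzero differentials. Then the number of geometrically distinct closed orbits on $\{H=\varepsilon^2/2\}$ tends to infinity as $\varepsilon\to0$.*

**Proof of Theorem 5.** Put $c=\max f$. For no $K$ does $S_0$ have a critical point $(x,z)$ with $f(x)=c$. Indeed, $z$ would be an eigenvector of (2.1). By rational independence it would belong to a single pair $(j,k)$, and criticality in $x$ would give $da_j(x)=0$.

Given $\eta$, fix $\tau_*$ and $K$ as in the proof of Theorem 1 with $\alpha=1$. By compactness there is $\eta'\in(0,\eta)$ such that, for small $\varepsilon$, all critical points of $S_\varepsilon$ in $D$ have $f(x)<c-3\eta'$. The orbit found in Theorem 1 therefore lies near
$$\{c-2\eta\le f\le c-3\eta'\}.$$
Now repeat the argument with $\eta'$ in place of $\eta$. After $r$ steps we have $r$ disjoint compact sets, and every sufficiently low level has a closed orbit near each of them. This proves Theorem 5.

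**E) Examples.**

The bound in Theorem 3 is attained. Take $P=\mathbb CP^m\times\mathbb C^n$, $M=\mathbb CP^m\times\{0\}$ and
$$H(x,v)=\frac1{2\mu(x)}\sum_{j=1}^n\lambda_j|v_j|^2,\qquad\mu(x)=\frac{\sum_l\mu_l|x_l|^2}{\sum_l|x_l|^2}.$$
Let each of the families $(\lambda_j)$ and $(\mu_l)$ be positive and rationally independent. The level $\{H=e\}$ is the zero level of $\frac12\sum\lambda_j|v_j|^2-e\mu(x)$. For all but countably many $e$, the flow of this function is a dense subgroup of the standard torus $T^{m+n}$. Its closed orbits are then those for which $x$ is a fixed point and exactly one $v_j$ is nonzero. They and their iterates are nondegenerate, and there are $n(m+1)=n\,\mathrm{SB}(M)$ of them.

For coisotropic $M$ there may be no closed orbits, as Zehnder's example [Z] shows. Give the torus $T^4$ a constant symplectic form for which the Hamiltonian field of $dx_4$ has an irrational direction. Then $H=1-\cos x_4$ has no closed orbit on any low positive level.
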